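\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Persistent oscillations and infinite-dimensional global attractors for globally coupled tent maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Kaneko's system of globally coupled tent maps in the limit of infinitely many units. Simulations and formal arguments from the 1990s indicate that its mean field keeps oscillating however weak the coupling $\eps\ne0$ is. We prove this for almost every slope in $(\sqrt2,2)$, every sufficiently small $\eps\neq0$ and a generic initial density. We also show that the oscillation has size $\exp(-|\eps|^{-2+o(1)})$ and that the global attractor has infinite dimension. Additive noise of size $\sigma$ reduces the dimension to $O(\log(1/\sigma))$. At each step the density is translated by an amount that depends on the density itself. We treat this translation by one-sided Lipschitz and quasi-stability estimates of the kind used by Chueshov and Rezounenko for state-dependent delay.
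\end{abstract}

\section{Introduction}

Globally coupled maps are a basic model of a large population of chaotic units that interact through their average, the mean field. For uncoupled mixing units the mean field settles to a constant as the population grows. Kaneko \cite{Kaneko90} observed that a very weak coupling can prevent this, and called the effect a violation of the law of large numbers. For infinitely many units it means that the solutions of a nonlinear transfer operator equation fail to reach equilibrium \cite{PK,Kaneko95}. Most of the rigorous theory concerns the opposite situation. For smooth expanding and Anosov maps, weak coupling leaves a unique attracting equilibrium; see \cite{Keller00,Galatolo,BLS} and the survey \cite{Tanzi}.

The simplest units that show Kaneko's effect are tent maps. Ershov and Potapov \cite{EP} traced it to the jumps of the invariant density. Their formal analysis, and the later work \cite{CM,NK98,NK99}, lead to three predictions for a typical slope:
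\begin{itemize}
\item the mean field oscillates at arbitrarily weak coupling $\eps$;
\item the amplitude is roughly $\exp(-\mathrm{const}/\eps^2)$;
\item the collective motion is not low-dimensional.
\end{itemize}
Chawanya and Morita \cite{CM} also found exceptional slopes at which the effect is absent, so a proof must use fine properties of the slope. Bardet, Keller and Zweim\"uller point out the lack of a rigorous treatment in the introduction to \cite{BKZ}.

In this paper we prove the three predictions for the infinite population. We first construct the dynamical system and its global attractor (Theorem~\ref{th:wp}) and estimate the difference of two solutions (Proposition~\ref{pr:diff}). The main result is Theorem~\ref{th:main}. For almost every slope and every small $\eps\ne0$ it shows that a generic mean field does not converge, that its oscillation has size $\exp(-|\eps|^{-2+o(1)})$, and that the attractor contains balls of every dimension. Noise makes the dimension finite (Proposition~\ref{pr:noise}), an effect seen numerically for quadratic units in \cite{SCK}.

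The closest rigorous results known to us produce several equilibria. They do so at sufficiently strong coupling \cite{BKZ,BL}, or at arbitrarily weak coupling for a discontinuous model \cite{Selley}. In the present model the equilibrium is unique. As far as we know, none of the three predictions had been proved.

The method comes from the paper of Chueshov and Rezounenko \cite{CR} on parabolic equations with state-dependent delay. Their delay term is not Lipschitz. They bound its increment in a weaker norm, using the regularity of only one of the two solutions; this is the ``almost Lipschitz'' property of \cite{MNP}. They then bound the difference of two solutions by a decaying term plus a lower-order term, which is a quasi-stability estimate \cite{Ch}. We apply the same two steps to a state-dependent translation in space. With noise they give finite dimension, as in \cite{CR}. Without noise they reduce the problem to a scalar delay equation whose kernel is bounded but does not decay.

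The generating function of this kernel is a susceptibility function of the tent map \cite{Baladi}. Such functions typically have a natural boundary \cite{BMS}. We need more, namely growth and value distribution properties like those of random series \cite{SZ,Kahane,NNS}. We obtain them by comparing parameter space with phase space, an idea used for critical orbits in \cite{Bruin,Schn}.

\section{Model description}

We consider the recursion
\begin{equation}\label{eq:main}
\rho_{n+1}(x)=(L\rho_n)(x-u_n),\qquad u_n=b\,\xi(\rho_n),\qquad
\xi(\rho)=\int T\,(\rho-\rho_*)\,dx
\end{equation}
for probability densities on $\R$. Here $b\in\R$ is the coupling,
\[
T(x)=T_s(x)=1-s|x|,\qquad (Lg)(y)=s^{-1}\sum_{T(x)=y}g(x),
\]
and $\rho_*=L\rho_*$ is the invariant density of $T$ (Theorem~\ref{th:tent}). We write $\tau_ug=g(\cdot-u)$ and abbreviate \eqref{eq:main} to $\rho_{n+1}=S\rho_n$.

\begin{assumption}[Basic hypotheses]\label{as:basic}
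\leavevmode
\begin{itemize}
\item[\bf (S)] The slope $s\in(\sqrt2,2)$ is transcendental.
\item[\bf (I)] Densities vanish outside $I=[-R,R]$, where $1<R<1/(s-1)$. Thus $T(I)$ lies in the interior of $I$.
\end{itemize}
\end{assumption}

This assumption is in force throughout. Unless we say otherwise, positive constants $c,C$ depend only on $s$ and $R$.

The recursion \eqref{eq:main} is a normal form of Kaneko's system
\begin{equation}\label{eq:kaneko}
x^i_{n+1}=(1-\eps)f(x^i_n)+\frac{\eps}{N}\sum_{j=1}^Nf(x^j_n),\qquad f(x)=1-a|x|.
\end{equation}
To see this, put
\[
s=(1-\eps)a,\qquad b=\eps/(1-\eps),
\]
and let the $x^i_0$ be independent with a common compactly supported density. By induction on $n$, the empirical measure at time $n$ converges almost surely as $N\to\infty$. The limit density $\rho_n$ is transported to $\rho_{n+1}$ by the map $x\mapsto1-s|x|-bs\int|y|\rho_n\,dy$. Rescaling $x$ by the factor $1+bs\int|y|\rho_*\,dy$ gives \eqref{eq:main}. The limiting mean field of \eqref{eq:kaneko} equals $\xi(\rho_n)$, up to an additive constant and a constant factor $1+O(\eps)$.

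Let $\|\cdot\|$ be the norm of $L^1(\R)$. Let $BV$ be the space of functions of bounded variation that vanish outside $I$. Its norm $|g|_V$ is the total variation of the measure $g'$ on $\R$, and it dominates the $L^\infty$ norm. Our phase space is the complete metric space
\[
\cD=\Big\{\rho\in BV:\ \rho\ge0,\ \int\rho\,dx=1\Big\}
\]
with the distance given by $|\cdot|_V$. We have
\begin{equation}\label{eq:elem}
\|Lg\|\le\|g\|,\qquad |Lg|_V\le2|g|_V,\qquad \|\tau_ug-\tau_vg\|\le|u-v|\,|g|_V .
\end{equation}
Since $|T|\le R$ on $I$, this gives the almost Lipschitz estimate
\begin{equation}\label{eq:almost}
\|S\tilde\rho-S\rho\|\le\big(1+2R|b|\,|\tilde\rho|_V\big)\|\tilde\rho-\rho\| .
\end{equation}

We shall need the explicit form of $\rho_*$ (cf.\ \cite{ITN}). Put $x_k=x_k(s)=T^k(0)$, $e_1=1$ and $e_{k+1}=-e_k\sgn x_k$. By induction,
\begin{equation}\label{eq:knead}
e_nx_n=s^nD_n(1/s),\qquad\text{where } D_n(t)=\sum_{j=1}^ne_jt^j ,
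\end{equation}
and $x_n\ne0$ for $n\ge1$ by (S). Differentiating $\rho_*=L\rho_*$, we see that the measure $\mu=-\rho_*'$ satisfies
\[
\mu=\rho_*(1-)\,\delta_1-s^{-1}T_\#(\sgn(x)\,\mu),
\]
where $T_\#$ denotes push-forward. The right-hand side is a contraction in total variation. Iterating it gives $\mu=\sum_{j\ge1}w_j\delta_{x_j}$, where $w_j=w\,e_js^{-j}$ and $w$ is a constant. Hence
\begin{equation}\label{eq:jumps}
\int\varphi'\rho_*\,dx=\sum_jw_j\varphi(x_j)\ \text{ for Lipschitz }\varphi,\qquad
\sum_jw_j=0,\qquad\sum_jw_jx_j=1 .
\end{equation}
Finally, define
\begin{equation}\label{eq:K}
K_l=\sum_{j\ge1}w_jx_{j+l},\qquad K(z)=\sum_{l\ge1}K_lz^l,\qquad f_b(z)=1-bK(z).
\end{equation}
The sequence $K_l$ is bounded, so $K$ and $f_b$ are analytic in the unit disc.

\section{Well-posedness}

We first treat the translations $u_k$ as given. Set
\[
F_{n,k}=(T+u_{n-1})\circ\dots\circ(T+u_k),\qquad
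L_{n,k}=\tau_{u_{n-1}}L\cdots\tau_{u_k}L ,
\]
so that $\int\varphi\,L_{n,k}g\,dx=\int(\varphi\circ F_{n,k})\,g\,dx$. The next lemma is of a standard type \cite{KL,CoR}.

\begin{lemma}[Loss of memory]\label{le:memory}
There are $\bar u\in(0,1/4]$ and $\theta\in(0,1)$ such that $T(I)+[-\bar u,\bar u]\subset I$ and, whenever all $|u_k|\le\bar u$,
\begin{equation}\label{eq:memory}
|L_{n,k}g|_V\le C_0\theta^{n-k}|g|_V+C_0\Big|\int g\,dx\Big|,\qquad g\in BV .
\end{equation}
\end{lemma}

\begin{proof}
The map $F_{k+2,k}$ has slopes $\pm s^2$ and turning points $0$ and $\pm(1+u_k)/s$. Each of its intervals of monotonicity $J$ has length at least $3/8$, so $|g1_J|_V\le2\operatorname{Var}_Jg+6\int_J|g|$. Summing over $J$ gives $|L_{k+2,k}g|_V\le2s^{-2}|g|_V+3\|g\|$. Therefore
\begin{equation}\label{eq:LY}
|L_{n,k}g|_V\le C(\sqrt2/s)^{n-k}|g|_V+C\|g\| .
\end{equation}
A telescoping sum, \eqref{eq:elem} and \eqref{eq:LY} give $\|L_{k+p,k}g-L^pg\|\le Cp\bar u|g|_V$. If $\int g=0$, then \eqref{eq:gap} and \eqref{eq:LY} yield
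\[
|L_{k+2p,k}g|_V\le C\big((\sqrt2/s)^p+\theta_0^p+p\bar u\big)|g|_V .
\]
Choose $p$ and then $\bar u$ so that the factor on the right is at most $1/2$. This proves \eqref{eq:memory} when $\int g=0$. In general subtract $\rho_*\int g$ from $g$, and apply \eqref{eq:LY} to $\rho_*$.
\end{proof}

From now on
\[
b_0=\frac{\bar u}{4R},\qquad \cB=\{\rho\in\cD:\ |\rho|_V\le C_0+1+2|\rho_*|_V\}.
\]

\begin{definition}[Driven orbit]
A \emph{driven orbit} is a sequence $\rho_n\in\cD$ with $\rho_{n+1}=\tau_{u_n}L\rho_n$ for some numbers $|u_n|\le\bar u$. It is a \emph{trajectory} if $u_n=b\,\xi(\rho_n)$ for all $n$.
\end{definition}

Suppose that $u=(u_n)$ is given for all negative times. By \eqref{eq:memory} it drives exactly one orbit that is bounded in $BV$, namely $\rho_n[u]=\lim_{k\to-\infty}L_{n,k}\rho_*$. This orbit lies in $\cB$.

\begin{theorem}\label{th:wp}
Let $|b|\le b_0$. Then $S$ maps $\cD$ into itself, and $\cB$ absorbs every bounded subset of $\cD$. The map $S$ has a global attractor $\fA\subset\cB$ (Definition~\ref{def:attr}). It consists of the values of all trajectories $(\rho_n)_{n\in\Z}$ that are bounded in $BV$.
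\end{theorem}

\begin{proof}
We have $|b\,\xi(\rho)|\le2R|b|\le\bar u/2$, so the first two claims follow from Lemma~\ref{le:memory}. The set $\cB$ is compact in $L^1$, and $S$ is $L^1$-continuous on it by \eqref{eq:almost}. Define $\fA$ by the last sentence of the theorem. It is clearly invariant. By a diagonal argument it is compact and contains every $L^1$-limit of points $S^{n_j}\rho^j$ with $n_j\to\infty$ and $\rho^j$ bounded in $\cD$. This is the attraction property.
\end{proof}

The following proposition is our main tool. In its proof the translations act on only one of the two orbits.

\begin{proposition}[Difference of two orbits]\label{pr:diff}
Let $\rho_n$ and $\tilde\rho_n$, $n\ge0$, be driven by $u$ and $\tilde u$. Put $v_n=\tilde u_n-u_n$, and let $L_{n,k}$ refer to $u$.
\begin{enumerate}
\item[\bf (a)] If all $\tilde\rho_k$ lie in $\cB$, then
\begin{equation}\label{eq:qs}
\|\tilde\rho_n-\rho_n\|\le C\theta^n|\tilde\rho_0-\rho_0|_V+C\sum_{l=1}^n\min\{|v_{n-l}|,\theta^l\}.
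\end{equation}
The last sum is at most $C\sup_k|v_k|^{1/2}$.
\item[\bf (b)] There are numbers $K_{n,l}$ with $|K_{n,l}|\le C|\tilde\rho_{n-l}|_V$ such that
\begin{equation}\label{eq:resp}
\xi(\tilde\rho_n)-\xi(\rho_n)=\int T\,L_{n,0}(\tilde\rho_0-\rho_0)\,dx+\sum_{l=1}^nK_{n,l}v_{n-l}.
\end{equation}
If $|u_k|$, $|\tilde u_k|$ and $\|\tilde\rho_k-\rho_*\|$ are at most $\delta$ for $n-l\le k<n$, then
\begin{equation}\label{eq:kernel}
|K_{n,l}-K_l|\le Cs^l\delta .
\end{equation}
\end{enumerate}
The same holds for the orbits $\rho_n[u]$ and $\rho_n[\tilde u]$, with the initial terms omitted and the sums taken over all $l\ge1$.
\end{proposition}

\begin{proof}
By induction on $n$,
\begin{equation}\label{eq:duhamel}
\tilde\rho_n-\rho_n=L_{n,0}(\tilde\rho_0-\rho_0)+\sum_{k=0}^{n-1}L_{n,k+1}g_k,\qquad
g_k=(\tau_{\tilde u_k}-\tau_{u_k})L\tilde\rho_k .
\end{equation}
Here $\int g_k=0$, $\|g_k\|\le2|v_k||\tilde\rho_k|_V$ and $|g_k|_V\le4|\tilde\rho_k|_V$. The operators $L_{n,k}$ do not increase the $L^1$ norm and satisfy \eqref{eq:memory}. This gives \eqref{eq:qs}. To bound the sum, replace each minimum by a geometric mean.

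For (b) put $k=n-l$ and $\varphi=T\circ F_{n,k+1}$. Then
\[
\int T\,L_{n,k+1}g_k\,dx=\int_{u_k}^{\tilde u_k}\Psi(t)\,dt,\qquad
\Psi(t)=\int\varphi'(x+t)\,(L\tilde\rho_k)(x)\,dx .
\]
Let $K_{n,l}$ be the mean of $\Psi$ between $u_k$ and $\tilde u_k$. Integration by parts gives $|\Psi|\le2R|\tilde\rho_k|_V$ there. Since $|\varphi'|=s^l$, formula \eqref{eq:jumps} gives
\[
\Big|\Psi(t)-\sum_jw_j\varphi(x_j+t)\Big|\le s^l\|\tilde\rho_k-\rho_*\|\le s^l\delta .
\]
Since $T$ is $s$-Lipschitz, $|\varphi(x_j+t)-x_{j+l}|\le(s+\dots+s^l)\delta$ for $|t|\le\delta$. This proves \eqref{eq:kernel}.

For the last claim send the initial time to $-\infty$. The series converge because their $l$-th terms are $O(\theta^l)$.
\end{proof}

\begin{remark}
Inequality \eqref{eq:qs} corresponds to the quasi-stability estimate of \cite{CR}. However, its lower-order term is not bounded by a seminorm: when $|v_k|\equiv\delta$ and $n$ is large, it is of order $\delta\log(1/\delta)$. Theorem~\ref{th:main}(C) shows that finite dimension is really lost.
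\end{remark}

For the trajectory starting at $\rho_0$ we define the oscillation of the mean field by
\[
\osc(\rho_0)=\limsup_{n\to\infty}\xi(\rho_n)-\liminf_{n\to\infty}\xi(\rho_n).
\]

\begin{proposition}\label{pr:osc}
If $|b|\le b_0$, then every trajectory satisfies
\[
\limsup_{n\to\infty}|u_n|^2\le C\osc(\rho_0).
\]
In particular $\rho_*$ is the only fixed point of $S$.
\end{proposition}

\begin{proof}
Let $t$ be a limit point of $u_n$. The density $\rho^t(x)=(1+t)^{-1}\rho_*(x/(1+t))$ lies in $\cB$ and is invariant under $T+t$. It satisfies $|\xi(\rho^t)|=s|t|\int|x|\rho_*\,dx\le2|t|$. Apply \eqref{eq:qs} with $\tilde\rho_n\equiv\rho^t$, starting from a late time. This gives $\limsup\|\rho_n-\rho^t\|\le C\osc(\rho_0)^{1/2}$. Hence
\[
|t|\le2|b||t|+C\osc(\rho_0)^{1/2},
\]
and $2|b|\le1/8$. For a fixed point we get $u_n=0$, so it is an invariant density of $T$.
\end{proof}

\section{Long time dynamics}

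We impose three conditions on the critical orbit. The first limits its returns to the turning point. The other two say that $K$ has the size of a random power series.

\begin{assumption}[Typical slope]\label{as:typ}
\leavevmode
\begin{itemize}
\item[\bf (a)] $|x_k|\ge ck^{-3}$ for all $k\ge1$.
\item[\bf (b)] $\big|\sum_{l=1}^pK_le^{il\omega}\big|\le C\sqrt{p\log p}$ for all $p\ge2$ and $\omega\in\R$.
\item[\bf (c)] There is an interval $\Gamma\subset(0,\pi)$ of positive length with the following property. For every $\alpha>0$ and all sufficiently large integers $\nu$,
\[
\max_{2\le\lambda\le3}|K(e^{i\omega-\lambda/\nu})|\ge\nu^{1/2-\alpha}\qquad\text{for all }\omega\in\Gamma .
\]
\end{itemize}
\end{assumption}

\begin{theorem}\label{th:main}
Lebesgue almost every $s\in(\sqrt2,2)$ satisfies Assumption~\ref{as:typ}. For every such slope the following statements hold.
\begin{enumerate}
\item[\bf (A)] If $0<|b|\le b_0$, there is $\delta>0$ such that $\osc(\rho_0)\ge\delta$ for all $\rho_0$ in a residual subset of $\cD$.
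\item[\bf (B)] For every $\kappa>0$ there is $b_\kappa>0$ such that, for $0<|b|\le b_\kappa$,
\[
\exp\big(-|b|^{-2-\kappa}\big)\le\osc(\rho_0)\le R\diam_{L^1}\fA\le\exp\Big(-\frac{c}{b^2\log(1/|b|)}\Big).
\]
The first inequality holds on a residual subset of $\cD$, and the second on all of $\cD$.
\item[\bf (C)] If $0<|b|\le b_0$, then $\fA\subset L^1$ contains a homeomorphic copy of the closed unit ball of $\R^d$ for every $d$. Hence its topological, Hausdorff and fractal dimensions are infinite.
\end{enumerate}
\end{theorem}

\begin{remark}
In terms of \eqref{eq:kaneko}, we let $N\to\infty$ before $n\to\infty$, and in (B) we keep $s=(1-\eps)a$ fixed as $\eps\to0$. We make no claim about the opposite order of limits or about time averages. Part (B) determines the exponent $2$ in the amplitude law, but not the constant.
\end{remark}

Subsections \ref{ss:char}--\ref{ss:dim} prove (A)--(C) under Assumption~\ref{as:typ}. Subsection~\ref{ss:typ} verifies that assumption for almost every slope.

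\subsection{The characteristic equation}\label{ss:char}

The linear equation $u_n=b\sum_lK_lu_{n-l}$ has the growing solution $z^{-n}$ whenever $f_b(z)=0$ and $|z|<1$. We now locate such zeros. Summation by parts in Assumption~\ref{as:typ}(b) gives
\begin{equation}\label{eq:growth}
|K(z)|\le C\sqrt{t\log t}\qquad\text{for }|z|\le1-1/t,\quad t\ge2 .
\end{equation}

\begin{proposition}[Unstable roots]\label{pr:roots}
\leavevmode
\begin{enumerate}
\item[\bf (a)] For every real $b\ne0$, the function $f_b$ has infinitely many zeros in the unit disc.
\item[\bf (b)] Fix $0<\kappa<1$ and put $\nu=\lfloor|b|^{-2-\kappa}\rfloor$. For all small $b\ne0$, the function $f_b$ has a zero $z_0$ with $|z_0|\le e^{-1/\nu}$.
\item[\bf (c)] With the same $\nu$, for all small $b\neq0$ there is $r\in[1-\frac1{2\nu},1-\frac1{3\nu}]$ such that $|f_b(z)|\ge\exp(-|b|^{-3\kappa})$ for $|z|=r$.
\end{enumerate}
\end{proposition}

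\begin{proof}
We prove (a) and (b) together, by contradiction. If (a) fails, let $P$ be a polynomial whose zeros, with multiplicity, are those of $f_b$ in the disc. Put $F=(K-1/b)/P$, set $\kappa=1/2$, and let $\nu\to\infty$ with $b$ fixed. If (b) fails along a sequence $b\to0$, put $F=K-1/b$. In both cases $F$ has no zero in $|z|\le e^{-1/\nu}$.

Choose $\alpha>0$ with $(\frac12-7\alpha)(2+\kappa)>1$. Then $1/|b|=o(\nu^{1/2-\alpha})$. By \eqref{eq:growth}, for large $\nu$ the function
\[
H(z)=(\tfrac12+\alpha)\log\nu-\log|F(z)|
\]
is positive and harmonic in $|z|<e^{-1/\nu}$.

Let $\omega\in\Gamma$. By Assumption~\ref{as:typ}(c), $H(e^{i\omega-\lambda/\nu})\le2\alpha\log\nu+O(1)$ for some $\lambda\in[2,3]$. Harnack's inequality in the half-plane $\re\lambda>1$ gives
\[
H(e^{i\omega-2/\nu})\le4\alpha\log\nu+O(1),\qquad\omega\in\Gamma .
\]
Fix a point $\zeta$ of the unit disc whose Poisson kernel $(1-|\zeta|^2)/|e^{i\omega}-\zeta|^2$ is at most $1/2$ outside the arc $e^{i\Gamma}$. Poisson's formula on the circle $|z|=e^{-2/\nu}$ gives
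\[
H(e^{-2/\nu}\zeta)\le4\alpha\log\nu+\tfrac12H(0)+O(1).
\]
Both $H(0)$ and $H(e^{-2/\nu}\zeta)$ equal $(\frac12+\alpha)\log\nu+\log|b|+O(1)$. Therefore
\[
(\tfrac12-7\alpha)\log\nu\le\log(1/|b|)+O(1),
\]
which is false in both cases.

We turn to (c). By \eqref{eq:growth}, $|f_b|\le\nu$ for $|z|\le1-\frac1{8\nu}$. Since $f_b(0)=1$, Jensen's formula shows that there are at most $C\nu\log\nu$ zeros in $|z|\le1-\frac1{4\nu}$. So we can choose $r$ in the stated interval at distance at least $\nu^{-3}$ from all their moduli.

Put $h=|b|^{2-\kappa}$ and $Q=\nu h\sim|b|^{-2\kappa}$. Given $z=re^{i\omega}$, let $z_*=(1-h)e^{i\omega}$. By \eqref{eq:growth}, $|f_b(z_*)|\ge1/2$. Let $\Delta$ be the disc with centre $z_*$ and radius $h-\frac1{4\nu}$. Jensen's formula in the concentric disc of radius $h-\frac1{8\nu}$ shows that $\Delta$ contains at most $CQ\log\nu$ zeros.

Now apply the Poisson--Jensen formula in $\Delta$ to $\log(\nu/|f_b|)$. This function is nonnegative, and its mean on $\partial\Delta$ is at most $\log(2\nu)$. The point $z\in\Delta$ is at distance at least $\frac1{12\nu}$ from $\partial\Delta$, so its Poisson kernel is at most $24Q$. Each zero contributes at most $3\log\nu$. Hence
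\[
\log(\nu/|f_b(z)|)\le CQ\log^2\nu\le|b|^{-3\kappa}.\qedhere
\]
\end{proof}

\subsection{Size of the attractor}

\begin{proposition}\label{pr:upper}
For all small $b\neq0$ the last two inequalities of Theorem~\ref{th:main}(B) hold.
\end{proposition}

\begin{proof}
The limit points of $\xi(\rho_n)$ are values of $\xi$ on $\fA$, so $\osc(\rho_0)\le R\diam_{L^1}\fA$.

Let $(\rho_n)_{n\in\Z}$ be a trajectory in $\fA$ other than the equilibrium. Write $\delta=\sup_n|u_n|=s^{-\Lambda}$. Since $\delta\le2R|b|$, the number $\Lambda$ is large. Proposition~\ref{pr:diff} with $\tilde\rho_n\equiv\rho_*$ gives
\[
u_n=b\sum_{l\ge1}K_{n,l}u_{n-l}.
\]
We split this sum at
\[
p=\lfloor\Lambda-4\log_s\Lambda\rfloor\qquad\text{and}\qquad q=p+\lceil5\log\Lambda/\log(1/\theta)\rceil .
\]
We have $s^p\delta\le\Lambda^{-4}$. By \eqref{eq:kernel}, replacing $K_{n,l}$ by $K_l$ for $l\le p$ changes the sum by at most $C\delta\Lambda^{-4}$.

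Next let $l>p$ and $k=n-l$. The function $g_k$ in \eqref{eq:duhamel} equals $\pm\sum_jw_j1_{J_j}$, where $J_j$ is the interval between $x_j$ and $x_j+u_k$. For $j\le p$ and $0\le i<p$, the interval $F_{k+1+i,k+1}(J_j)$ lies within $Cs^i\delta\le C\Lambda^{-4}$ of $x_{j+i}$. By Assumption~\ref{as:typ}(a) it does not contain $0$. Hence $L_{k+1+p,k+1}1_{J_j}$ is $s^{-p}$ times the indicator of an interval. The terms with $j>p$ have total variation $O(s^{-p})$, and so do their images by \eqref{eq:LY}. Thus
\[
|L_{k+1+p,k+1}g_k|_V\le Cs^{-p}\le C\Lambda^4\delta .
\]
Since $\int g_k=0$, Lemma~\ref{le:memory} gives $|K_{n,l}u_{n-l}|\le C\Lambda^4\delta\,\theta^{l-p}$. We use this bound for $l>q$ and obtain
\begin{equation}\label{eq:trunc}
|u_n|\le|b|\Big|\sum_{l=1}^pK_lu_{n-l}\Big|+C|b|\sum_{l=p+1}^q|u_{n-l}|+C|b|\frac{\delta}{\Lambda}.
\end{equation}

Shift time so that $|u_0|\ge\delta/2$, and put $\mathcal N(y)^2=\sum_{n\le0}e^{2n/\Lambda}|y_n|^2$. Then $\delta/2\le\mathcal N(u)<\infty$. By Parseval's identity, the first sum in \eqref{eq:trunc} has $\mathcal N$-norm at most
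\[
\sup_\omega\Big|\sum_{l=1}^pK_le^{l/\Lambda}e^{il\omega}\Big|\,\mathcal N(u)\le C\sqrt{\Lambda\log\Lambda}\;\mathcal N(u).
\]
Here we used Assumption~\ref{as:typ}(b) and summation by parts. Since $q\le2\Lambda$, the second sum has norm at most $C(\log\Lambda)\,\mathcal N(u)$. The constant sequence $\delta/\Lambda$ has norm at most $C\mathcal N(u)$. Therefore $1\le C|b|\sqrt{\Lambda\log\Lambda}$, which implies
\[
\Lambda\ge\frac{c}{b^2\log(1/|b|)}.
\]
Finally, $\|\rho_n-\rho_*\|\le Cs^{-\Lambda/2}$ by Proposition~\ref{pr:diff}(a).
\end{proof}

\subsection{Persistent oscillations}

We first find a perturbation of the initial density whose direct effect on the mean field occurs at a single late time.

\begin{lemma}\label{le:kick}
Let $|u_k|\le\bar u$ for $k\ge0$, and let $J\subset I$ be an open interval. For infinitely many $N$ there is a step function $\phi$, supported in $J$, such that $\int\phi\,dx=0$ and
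\[
\int T\,L_{n,0}\phi\,dx=\begin{cases}1,&n=N,\\0,&n\ne N.\end{cases}
\]
\end{lemma}

\begin{proof}
We define open intervals $J_n\subset I$, starting from $J_0=J$. If $0\in J_n$, call $n$ a cutting time and let $J_n'$ be the longer component of $J_n\setminus\{0\}$. Otherwise let $J_n'=J_n$. Put $J_{n+1}=T(J_n')+u_n$.

If at most one of $n$ and $n+1$ is a cutting time, then $|J_{n+2}|\ge\frac12s^2|J_n|$. The lengths are bounded and $s^2>2$. Hence there are infinitely many $N$ such that both $N$ and $N+1$ are cutting times. Fix such an $N$.

Take an odd step function $\psi_1$, supported in $J_{N+1}$, with $\int x\psi_1\,dx=1$. Write $\psi_1=\tau_{u_N}L\psi$ with $\psi$ supported in $J_N'$. The operator $L$ annihilates odd functions. So we may add to $\psi$ an odd step function supported in $J_N$ and arrange that $\int\psi\,dx=\int x\psi\,dx=0$.

There is a subinterval of $J$ which $F_{N,0}$ maps onto $J_N$ and on which $F_{1,0},\dots,F_{N,0}$ are all affine. Let $\phi$ be supported there, with $L_{N,0}\phi=\psi$. Then $\phi$ is orthogonal to affine functions, which settles the case $n<N$. For $n=N$ the integral equals $\int x\psi_1\,dx=1$. For $n>N$ it vanishes because $\psi_1$ is odd.
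\end{proof}

\begin{proposition}[Generic escape]\label{pr:escape}
There is $C_*>0$ with the following property. Let $0<|b|\le b_0$, let $f_b(z_0)=0$, and let $\max\{|z_0|,0.9\}<r<1$. Put $\mu=\min_{|z|=r}|f_b(z)|$, and suppose that $\Lambda\ge1$ satisfies
\begin{equation}\label{eq:cond}
C_*r^\Lambda<\mu\,(1-r)(r-|z_0|)^{1/2}.
\end{equation}
Then $\limsup|u_n|\ge s^{-2\Lambda}$ for all $\rho_0$ in a residual subset of $\cD$.
\end{proposition}

\begin{proof}
By \eqref{eq:almost}, the sets
\[
\mathcal T_j=\{\rho_0\in\cD:\ |u_n|\le s^{-2\Lambda}\text{ for all }n\ge j\}
\]
are closed. It suffices to show that they have empty interior. Suppose that $\mathcal T_j$ contains a ball of $\cD$ with centre $\rho_0$. Apply \eqref{eq:memory}, and compare with the equilibrium by \eqref{eq:qs} from time $j$ on. We find $N_0\ge j$ such that every trajectory $\tilde\rho_k$ starting in this ball satisfies
\begin{equation}\label{eq:trapped}
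\tilde\rho_k\in\cB,\qquad\|\tilde\rho_k-\rho_*\|\le Cs^{-\Lambda},\qquad k\ge N_0 .
\end{equation}

Since $\rho_0\in BV$, it has a positive lower bound on some interval $J$. Apply Lemma~\ref{le:kick} to $J$ and to the trajectory of $\rho_0$, taking $N\ge N_0$. For small $\eta>0$ the density $\tilde\rho_0=\rho_0+\eta\phi$ lies in the ball. By \eqref{eq:resp}, the difference $v=\tilde u-u$ satisfies
\[
v_n=b\eta\,1_{n=N}+b\sum_{l=1}^nK_{n,l}v_{n-l}.
\]
In particular $v_n=0$ for $n<N$. For $n-l\ge N$, Proposition~\ref{pr:diff}(b) and \eqref{eq:trapped} give $|K_{n,l}-K_l|\le C\min\{1,s^{l-\Lambda}\}$.

Define, for $|z|<1$,
\[
\hat v(z)=\sum_{n\ge0}v_{N+n}z^n,\qquad
\hat y(z)=\sum_{n\ge1}z^n\sum_{l=1}^n(K_{N+n,l}-K_l)v_{N+n-l}.
\]
Both series converge because $v$ is bounded, and
\begin{equation}\label{eq:gen}
f_b(z)\,\hat v(z)=b\,(\eta+\hat y(z)).
\end{equation}
Let $\|\cdot\|_r$ be the normalized $L^2$ norm on the circle $|z|=r$. Young's inequality gives $\|\hat y\|_r\le E\|\hat v\|_r$, where
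\[
E=C\sum_{l\ge1}r^l\min\{1,s^{l-\Lambda}\}\le\frac{C_1r^\Lambda}{1-r}.
\]
The last step uses $rs>1.2$. Take $C_*=2C_1$, so that $2E<\mu(r-|z_0|)^{1/2}\le\mu$. Then \eqref{eq:gen} gives $\|\hat v\|_r\le2\eta/\mu$. Evaluating \eqref{eq:gen} at $z_0$ and using the Cauchy--Schwarz inequality, we get
\[
\eta=|\hat y(z_0)|\le(r-|z_0|)^{-1/2}\|\hat y\|_r\le(r-|z_0|)^{-1/2}\,\frac{2E\eta}{\mu}<\eta ,
\]
a contradiction.
\end{proof}

To prove (A), take any zero $z_0$ from Proposition~\ref{pr:roots}(a) and any admissible $r$ with $\mu>0$. Then \eqref{eq:cond} holds for large $\Lambda$. Propositions \ref{pr:escape} and \ref{pr:osc} give $\osc(\rho_0)\ge cs^{-4\Lambda}$ on a residual set.

For (B), take $z_0$ and $r$ from Proposition~\ref{pr:roots}(b),(c), and put $\Lambda=|b|^{-2-5\kappa}$. Then $r^\Lambda\le\exp(-\frac13|b|^{-4\kappa})$, while the right-hand side of \eqref{eq:cond} is at least $c\nu^{-3/2}\exp(-|b|^{-3\kappa})$. So \eqref{eq:cond} holds for small $b$, and on a residual set
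\[
\osc(\rho_0)\ge cs^{-4\Lambda}\ge\exp(-|b|^{-2-6\kappa}).
\]
Since $\kappa$ is arbitrary, this and Proposition~\ref{pr:upper} prove (B).

\subsection{Dimension with and without noise}\label{ss:dim}

We prove (C) by the Lyapunov--Perron method. The function $f_b$ has real coefficients. By Proposition~\ref{pr:roots}(a), for arbitrarily large $d$ it has $d$ distinct zeros $z_1,\dots,z_d$ that form a set closed under conjugation. Fix $r\in(\max|z_i|,1)$ such that $f_b\ne0$ on $|z|=r$.

Let $Y$ be the Banach space of real sequences $(u_n)_{n\le0}$ with norm $|u|_Y=\sup_nr^n|u_n|$. The operator
\[
(Au)_n=u_n-b\sum_{l\ge1}K_lu_{n-l}
\]
is bounded on $Y$. It vanishes on the $d$-dimensional space $Y_0$ of real sequences in the complex span of the sequences $(z_i^{-n})_{n\le0}$.

The operator $A$ has a bounded right inverse $B$. Indeed, near $|z|=r$ we have $1/f_b=\sum_{l\in\Z}\beta_lz^l$, with real $\beta_l$ and $\sum|\beta_l|r^l<\infty$. To define $By$, extend $y$ by zero to $n>0$, convolve with $(\beta_l)$, and restrict to $n\le0$. Since $(Au)_n$ involves no later times than $n$, we have $ABy=y$.

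For $|u|_Y\le\delta\le\bar u$ put
\[
\mathcal R(u)_n=b\,\xi(\rho_n[u])-b\sum_{l\ge1}K_lu_{n-l}.
\]
Then $\mathcal R(0)=0$. Proposition~\ref{pr:diff}(a) gives $\|\rho_n[u]-\rho_*\|\le C\delta^{1/2}$. By Proposition~\ref{pr:diff}(b), the Lipschitz constant of $\mathcal R$ on this ball is at most
\[
C\sum_{l\ge1}r^l\min\{1,s^l\delta^{1/2}\},
\]
which tends to $0$ with $\delta$. So for small $\delta$ and $y\in Y_0$ with $|y|_Y\le\delta/2$, the equation $u=y+B\mathcal R(u)$ has a unique solution $u(y)$ in the ball. The Lipschitz constant of $y\mapsto u(y)-y$ also tends to $0$ with $\delta$.

The identity $Au(y)=\mathcal R(u(y))$ says that $\rho_n[u(y)]$, $n\le0$, is a trajectory. It is bounded in $BV$, and so is its continuation to $n>0$. Hence
\[
\Phi(y)=\rho_{1-d}[u(y)]\in\fA ,
\]
and $\Phi$ is continuous into $L^1$ by \eqref{eq:qs}.

The map $\Pi u=(u_{1-d},\dots,u_0)$ is injective on $Y_0$, by the Vandermonde determinant. Hence $y\mapsto\Pi u(y)$ is injective for small $\delta$. The density $\Phi(y)$ determines $\Pi u(y)$ through \eqref{eq:main}, so $\Phi$ is injective as well. It therefore embeds a closed $d$-dimensional ball into $\fA$. This proves (C).

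\medskip
Now suppose that at each step every unit receives an independent noise, uniform on $[-\sigma,\sigma]$. The recursion becomes $S_\sigma\rho=\chi_\sigma*S\rho$, where $\chi_\sigma=(2\sigma)^{-1}1_{[-\sigma,\sigma]}$. The convolution restores the derivative lost in \eqref{eq:elem}, and the argument of \cite{CR} applies in its original form.

\begin{proposition}[Quasi-stability with noise]\label{pr:noise}
Let $|b|\le b_0$ and $0<\sigma\le\bar u/2$. Then $S_\sigma$ has a global attractor $\fA_\sigma$, whose fractal dimension in $BV$ is at most $C\log(1/\sigma)$. Assumption~\ref{as:typ} is not needed here.
\end{proposition}

\begin{proof}
The operators that replace $L_{n,k}$ are averages of operators covered by Lemma~\ref{le:memory}. So \eqref{eq:almost}, \eqref{eq:memory} and Theorem~\ref{th:wp} remain valid. Formula \eqref{eq:duhamel} holds with $\chi_\sigma*g_k$ in place of $g_k$. For two trajectories in $\fA_\sigma$,
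\[
|\chi_\sigma*g_k|_V\le\sigma^{-1}\|g_k\|\le C\sigma^{-1}|v_k| .
\]
Fix $p$ with $C_0\theta^p\le1/2$. Then
\[
|S_\sigma^p\tilde\rho_0-S_\sigma^p\rho_0|_V\le\tfrac12|\tilde\rho_0-\rho_0|_V+C\sigma^{-1}\max_{0\le k<p}|\tilde u_k-u_k| .
\]
By \eqref{eq:almost}, the map $\rho_0\mapsto(u_0,\dots,u_{p-1})$ is Lipschitz on $\fA_\sigma$, uniformly in $\sigma$. Theorem~\ref{th:qs} applies with $Z=\R^p$ and $m_Z\le(C/\sigma)^p$.
\end{proof}

\subsection{Almost every slope is typical}\label{ss:typ}

For a transcendental slope $s$ put
\[
m=\int x\rho_*\,dx,\qquad \ell(x)=x-m,\qquad c_l=\int\ell\cdot(\ell\circ T^{|l|})\,\rho_*\,dx,\qquad
\Sigma(\omega)=\sum_{l\in\Z}c_le^{il\omega}.
\]
By \eqref{eq:gap} the $c_l$ decay exponentially. So $\Sigma$ is continuous and even, and its mean $c_0$ is positive.

Let $D=\lim D_n$. By \eqref{eq:knead} we have $D(1/s)=0$. Together with \eqref{eq:jumps} this gives
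\[
1=\sum_jw_jx_j=w\sum_jD_j(1/s)=-w\sum_j\sum_{i>j}e_is^{-i}=-\frac ws\,D'(1/s),
\]
so $D'(1/s)\ne0$.

Consequently there are an integer $M\ge2$ and a closed interval $\Gamma\subset(0,\pi)$, with distinct rational endpoints, such that:
\begin{itemize}
\item \eqref{eq:gap} holds with this $M$ and with $\theta_0=1-1/M$ for all $g$ supported in $[-1,1]$;
\item $|D'(1/s)|\ge1/M$;
\item $\Sigma\ge1/M$ on $\Gamma$.
\end{itemize}
Let $G$ be the set of transcendental slopes with given $M$ and $\Gamma$. There are countably many such sets, so it suffices to treat one of them. In this subsection constants are uniform over $G$. The word ``measure'' means outer Lebesgue measure, for which the first Borel--Cantelli lemma remains valid.

Put
\[
P_j=\{x\in[-1,1]:\ T^j(x)=0\},\qquad \pi_j=s^{-j}\sum_{x\in P_j}\delta_x .
\]
The next lemma is a non-autonomous form of Nagaev's perturbation argument.

\begin{lemma}[Exponential sums]\label{le:nagaev}
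There is $t_*>0$ with the following property. Let $s\in G$, and let $t_1,\dots,t_j\in\mathbb C$ satisfy $|t_k|\le\bar t\le t_*$ and $j\bar t^{\,3}\le1$. Then
\begin{equation}\label{eq:nagaev}
\Big|\int\exp\Big(\sum_{k=1}^jt_k\,\ell\circ T^{k-1}\Big)d\pi_j\Big|
\le C\exp\Big(\frac12\re\sum_{k,k'=1}^jc_{k-k'}t_kt_{k'}\Big).
\end{equation}
In particular $\#P_j\le Cs^j$.
\end{lemma}

\begin{proof}
Let $g_0=\frac121_{[-1,1]}$, and define
\[
Z_k=\int e^{t_k\ell}g_{k-1}\,dx,\qquad g_k=Z_k^{-1}L(e^{t_k\ell}g_{k-1}).
\]
The left-hand side of \eqref{eq:nagaev} equals $2|g_j(0)Z_1\cdots Z_j|$. The discontinuities of $g_j$ lie among $x_1,\dots,x_{j+1}$, so $g_j$ is continuous at $0$ and $|g_j(0)|\le|g_j|_V$. We have
\begin{equation}\label{eq:gk}
g_k=L^kg_0+\sum_{i=1}^kL^{k-i+1}\Delta_i,\qquad \Delta_i=(Z_i^{-1}e^{t_i\ell}-1)g_{i-1},\qquad\int\Delta_i\,dx=0 .
\end{equation}

Suppose that $|g_i-L^ig_0|_V\le1$ for $i<k$. Then $Z_i=1+O(\bar t)$ and $|\Delta_i|_V\le C\bar t$ for $i\le k$. By \eqref{eq:gap}, $|g_k-L^kg_0|_V\le C\bar t$. For small $t_*$ this closes the induction. Thus all $g_k$ are well defined, and
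\[
|g_k-\rho_*|_V\le C(\bar t+\theta_0^k).
\]

Since $\int\ell\rho_*\,dx=0$, it follows that $Z_i=1+O(\bar t^{\,2}+\bar t\theta_0^i)$. Hence $\Delta_i-t_i\ell\rho_*$ has integral zero and variation $O(\bar t^{\,2}+\bar t\theta_0^i)$. Substituting in \eqref{eq:gk} gives
\[
\int\ell\,g_{k-1}\,dx=\sum_{i<k}t_ic_{k-i}+O(\bar t^{\,2}+k\theta_0^k).
\]
Expanding the exponential in $Z_k$ to second order, we find
\[
\log Z_k=t_k\sum_{i<k}t_ic_{k-i}+\tfrac12t_k^2c_0+O(\bar t^{\,3}+\bar t\,k\theta_0^k).
\]
Summation over $k$ completes the proof.
\end{proof}

\begin{lemma}[From slopes to points]\label{le:transfer}
Let $n$ be large, let $s\in G$, and let $T$ and $P_j$ refer to $s$. To each $s'\in G\cap[s-1/n,s)$ one can assign an integer $j<n$ and a point $x\in P_j$ so that:
\begin{enumerate}
\item[\bf (a)] $\sum_{k=1}^j|x_k(s')-T^{k-1}(x)|\le C$;
\item[\bf (b)] for $0<\eta\le1$, the slopes $s'$ with a given pair $(j,x)$ and with $|x_n(s')|\le\eta$ have measure at most $C\eta s^{-n}$.
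\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{th:tent}(ii) there is a $T$-orbit $(y_k)_{k\ge1}$ in $[-1,1]$ with $\sgn y_k=\sgn x_k(s')$ for all $k$. We have
\[
y_k=(\sgn y_k)\,\frac{1-y_{k+1}}{s},\qquad x_k(s')=(\sgn y_k)\,\frac{1-x_{k+1}(s')}{s'}.
\]
Subtracting gives $\sup_k|y_k-x_k(s')|\le C/n$.

Consider the component of $[-1,1]\setminus\bigcup_{j<n}P_j$ that contains $y_1$. The map $T^n$ is affine on it, so its length is at most $2s^{-n}$. One of its endpoints lies in some $P_j$ with $j<n$. Taking this endpoint as $x$ gives (a).

Each $x$ is an endpoint of at most two components. All slopes $s'$ that lead to the same component have the same polynomial $D_n$. On $[1/2,0.71]$ we have $|D_n''|\le C$ and $|D_n'-D'|\le Cn(0.71)^n$. So the definition of $G$ gives $|D_n'|\ge1/(2M)$ on $[1/s,1/(s-1/n)]$ for large $n$. By \eqref{eq:knead}, the condition $|x_n(s')|\le\eta$ implies $|D_n(1/s')|\le C\eta s^{-n}$. This proves (b).
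\end{proof}

\begin{proposition}\label{pr:typical}
Almost every slope in $G$ satisfies Assumption~\ref{as:typ}.
\end{proposition}

\begin{proof}
Given $n$, split $(\sqrt2,2)$ into $n$ equal intervals. For each such interval $U$ and each $s\in G\cap U$, we bound the measure of the bad slopes $s'<s$ in $G\cap U$. The bounds are uniform in $s$. Letting $s$ approach $\sup(G\cap U)$, we obtain the same bounds for all of $G\cap U$.

\emph{Condition (a).} By Lemma~\ref{le:transfer}(b) and the bound $\#P_j\le Cs^j$, the slopes in $G\cap U$ with $|x_n|\le n^{-3}$ have measure at most $Cn^{-3}$. Summing over $U$ gives $Cn^{-2}$, and the Borel--Cantelli lemma applies.

\emph{A reduction.} Take $\eta=1$ in Lemma~\ref{le:transfer}(b). The slopes with $j<n-\log^2n$ have measure at most $Cs^{-\log^2n}$. This is smaller than any power of $1/n$, so we discard them. For the other slopes, and for any weights $|\beta_k|\le1$,
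\begin{equation}\label{eq:reduce}
\sum_{k=1}^n\beta_k(x_k(s')-m)=\sum_{k=1}^j\beta_k\,\ell(T^{k-1}x)+O(\log^2n),
\end{equation}
where $m$ and $\ell$ refer to $s$. The slopes whose point $x$ lies in a set $E\subset P_j$ have measure at most $C\pi_j(E)$.

\emph{Condition (b).} For real weights, use \eqref{eq:nagaev} with $t_k=\pm\beta_k\sqrt{(\log n)/n}$. Markov's inequality gives, for every $A>0$,
\[
\pi_j\Big\{\Big|\sum_{k=1}^j\beta_k\,\ell\circ T^{k-1}\Big|>A\sqrt{n\log n}\Big\}\le Cn^{C-A}.
\]
Apply this to $\beta_k=1_{k\le n'}\cos k\omega$ and to $\beta_k=1_{k\le n'}\sin k\omega$, for all $n'\le n$ and all $\omega$ in a grid of mesh $n^{-2}$. For large $A$ the total exceptional measure is summable in $n$. Between neighbouring grid points the sums change by $O(1)$. So for almost every slope in $G$ and all large $n$ there is $m_n\in[-1,1]$ with
\[
\max_{n'\le n}\ \sup_\omega\Big|\sum_{k=1}^{n'}(x_k-m_n)e^{ik\omega}\Big|\le C\sqrt{n\log n}.
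\]
Since $\sum w_j=0$, we have $K_l=\sum_{j\le p}w_j(x_{j+l}-m_{2p})+O(s^{-p})$ for such a slope $s$. Condition (b) follows by taking $n=2p$.

\emph{Condition (c).} We first prove it with $X(z)=\sum_{k\ge1}x_kz^k$ in place of $K$. Fix a rational $\alpha\in(0,1/12)$, an integer $d\ge6/\alpha$, and distinct $\lambda_1,\dots,\lambda_d\in[2,3]$. Constants may now depend on these choices. Given $\nu$, put $n=\lceil\nu\log\nu\rceil$ and choose a grid of mesh $\nu^{-2}$ in $\Gamma$.

Suppose that for the slope $s'$ we have $\max_\lambda|X(e^{i\omega'-\lambda/\nu})|<\nu^{1/2-\alpha}$ for some $\omega'\in\Gamma$. Each of the following operations changes these values by $O(1)$: moving $\omega'$ to the nearest grid point $\omega$, cutting the series at $k=n$, and subtracting $m$ from its coefficients. By \eqref{eq:reduce}, the vector $\mathbf Y(x)\in\R^d$ with components
\[
Y_q(x)=\sum_{k=1}^je^{-\lambda_qk/\nu}\cos(k\omega)\,\ell(T^{k-1}x)
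\]
then satisfies $|\mathbf Y(x)|\le h:=2\sqrt d\,\nu^{1/2-\alpha}$.

We estimate the $\pi_j$-measure of this event by Esseen's smoothing device. If $\gamma$ is the standard Gaussian measure on $\R^d$, then
\begin{equation}\label{eq:esseen}
\pi_j\{|\mathbf Y|\le h\}\le2\int e^{-|\mathbf Y|^2/(2h^2)}d\pi_j
=2\iint e^{i\,y\cdot\mathbf Y/h}\,d\pi_j\,d\gamma(y).
\end{equation}
The region $|y|>\nu^\alpha$ contributes less than any power of $1/\nu$. For $|y|\le\nu^\alpha$ put
\[
\phi(v)=\sum_{q=1}^dy_qe^{-\lambda_qv},\qquad t_k=ih^{-1}\phi(k/\nu)\cos k\omega .
\]
Then $|t_k|\le C\nu^{2\alpha-1/2}$, so Lemma~\ref{le:nagaev} applies because $\alpha<1/12$.

It remains to evaluate the quadratic form in \eqref{eq:nagaev}. We have $|\phi(v)|+|\phi'(v)|\le C|y|e^{-2v}$, and the $c_l$ decay exponentially. So, with error $O(|y|^2)$, we may replace $\phi(k'/\nu)$ by $\phi(k/\nu)$ and let $k'$ run over $\Z$. This gives
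\begin{align*}
-h^2\sum_{k,k'=1}^jc_{k-k'}t_kt_{k'}&=\Sigma(\omega)\sum_{k=1}^j\phi(k/\nu)^2\cos^2k\omega+O(|y|^2)\\
&=\frac\nu2\,\Sigma(\omega)\int_0^\infty\phi^2\,dv+O(|y|^2)\ \ge\ c\,\nu|y|^2 .
\end{align*}
The second line uses $\Gamma\subset(0,\pi)$ and the linear independence of the functions $e^{-\lambda_qv}$. Thus the inner integral in \eqref{eq:esseen} has modulus at most $C\exp(-c\nu^{2\alpha}|y|^2)$, and
\[
\pi_j\{|\mathbf Y|\le h\}\le C\nu^{-\alpha d}\le C\nu^{-6}.
\]
There are $O(\nu^3\log^3\nu)$ choices of $U$, $j$ and $\omega$. The Borel--Cantelli lemma now gives condition (c) for $X$.

Finally, \eqref{eq:K} shows that for $0.9\le|z|<1$,
\[
K(z)=\sum_jw_jz^{-j}\Big(X(z)-\sum_{k\le j}x_kz^k\Big)=W(z)X(z)+O(1),\qquad W(z)=\sum_jw_jz^{-j}.
\]
The function $W$ is analytic for $|z|>1/s$ and is not identically zero. Replace $\Gamma$ by a closed subinterval on which $W(e^{i\omega})\ne0$. Since $\alpha$ can be arbitrarily small, condition (c) holds for $K$.
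\end{proof}

The algebraic slopes form a null set, so the proof of Theorem~\ref{th:main} is complete.

\appendix
\section{Appendix}

This appendix states the definitions and the published results used above.

\begin{theorem}[Tent maps]\label{th:tent}
Let $\sqrt2<s<2$, and let $I$ be as in Assumption~\ref{as:basic}.
\begin{enumerate}
\item[\rm(i)] The map $T_s$ has a unique invariant probability density $\rho_*$ on $I$. It belongs to $BV$ and is supported in $[1-s,1]$. There are $M>0$ and $\theta_0\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\Big|L^ng-\rho_*\int g\,dx\Big|_V\le M\theta_0^n|g|_V,\qquad g\in BV,\quad n\ge0 .
\end{equation}
\item[\rm(ii)] Let $\sqrt2<s'<s$, and suppose that $T_{s'}^k(0)\ne0$ for all $k\ge1$. Then there is $y\in[-1,1]$ with $\sgn T_s^{k-1}(y)=\sgn T_{s'}^k(0)$ for all $k\ge1$.
\end{enumerate}
\end{theorem}

On $[1-s,1]$, part (i) is the spectral gap theorem for a mixing piecewise expanding map \cite{ITN,HK}. It extends to $I$ because an iterate of $T_s$ maps $I$ into $[1-s,1]$. Part (ii) combines the monotonicity of the kneading sequence in the slope with the admissibility criterion for itineraries \cite{CE,MT}.

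\begin{definition}[Global attractor]\label{def:attr}
A \emph{global attractor} of $S:\cD\to\cD$ is a bounded set $\fA\subset\cD$, compact in $L^1$, such that $S\fA=\fA$ and
\[
\lim_{n\to\infty}\ \sup_{\rho\in E}\operatorname{dist}_{L^1}(S^n\rho,\fA)=0
\]
for every bounded set $E\subset\cD$.
\end{definition}

\begin{definition}[Fractal dimension]
Let $N(\delta)$ be the least number of balls of radius $\delta$ that cover a given compact set. The \emph{fractal dimension} of the set is $\limsup_{\delta\to0}\log N(\delta)/\log(1/\delta)$.
\end{definition}

The fractal dimension is at least the Hausdorff dimension, which in turn is at least the topological dimension \cite{HW}.

\begin{theorem}[\cite{Ch}; see also the appendix of \cite{CR}]\label{th:qs}
Let $E$ be a closed bounded subset of a Banach space, and let $\Phi$ be a map from $E$ into that space with $E\subset\Phi(E)$. Let $Q$ be a Lipschitz map, with constant $L_Q$, from $E$ into a Banach space $Z$. Let $n_Z$ be a compact seminorm on $Z$. Suppose that, for some $\gamma\in(0,1)$,
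\[
\|\Phi y-\Phi y'\|\le\gamma\|y-y'\|+n_Z(Qy-Qy'),\qquad y,y'\in E .
\]
Then $E$ is compact, and its fractal dimension is at most $\log m_Z/\log\frac2{1+\gamma}$. Here $m_Z$ is the largest size of a subset of the ball of radius $4L_Q/(1-\gamma)$ in $Z$ whose points have mutual $n_Z$-distances greater than $1$.
\end{theorem}

\end{document}
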